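\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\hP}{\widehat{\mathbb P}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Zero-temperature Ising dynamics, exchangeability and coarsening}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove a lower bound with the Lifshitz--Allen--Cahn exponent $1/2$ for coarsening in the planar Ising model quenched from infinite to zero temperature. For most times $t$, the domain wall through a typical boundary edge is close to a straight line over any length $1\ll n\ll\sqrt t/\log t$. We also show that on the torus of side $L$ every i.i.d.\ initial condition, biased or not, reaches a ground state by time $L^{2+o(1)}$ with probability at least $1/2-o(1)$. Both results come from a bound on entropy production, which forces the steps of a wall to be almost exchangeable, however the walls meet and reconnect.
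\end{abstract}

\section{Introduction}
\label{sec:intro}
A ferromagnet cooled abruptly from a disordered state breaks up into domains, which then grow. According to Lifshitz \cite{Lifshitz} and Allen and Cahn \cite{AC}, the walls between domains move by curvature, so that their radius of curvature at time $t$ is of order $t^{1/2}$. This law is the starting point of the theory of phase ordering \cite{Bray}, and its basic microscopic model is the zero-temperature stochastic Ising model in two dimensions (defined in Section~\ref{subsec:model}).

The behaviour of a single droplet in this model is well understood \cite{Spohn,CSS,CMST,LST1,LST2}. Droplet estimates also control initial conditions in which one sign is very rare, as shown by Fontes, Schonmann and Sidoravicius \cite{FSS} and, at positive temperature, by Gheissari and Sly \cite{GS}. These arguments need a surrounding sea of one phase. An unbiased initial condition offers no such sea, and its walls touch and reconnect everywhere. We prove that they nevertheless straighten at least at the predicted rate, up to one logarithmic factor.

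In finite volume the same law predicts that a system of side $L$ orders in time about $L^2$, unless it gets trapped in stripes \cite{Lipowski,SKR1,SKR2}. We obtain the corresponding upper bound, together with an explicit lower bound on the probability of avoiding the traps.

The proofs never follow an individual wall in time. Flipping the spin at a corner of a wall exchanges two consecutive steps, as in the classical mapping to the exclusion process \cite{Rost,Spohn}. We show that such an exchange changes the law of a typical wall at time $t$ by only about $t^{-1/2}$ in total variation, so that nearly $t^{1/2}$ exchanges can be afforded. This is in the spirit of the two-block estimate of Guo, Papanicolaou and Varadhan \cite{GPV}. Here all errors have to be small relative to the total length of the walls, which is unknown, and contacts between walls have to be controlled without losing any power of $t$.

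\subsection{Model}
\label{subsec:model}
\subsubsection{The dynamics}
\textbf{Convention} The letter $C$ stands for a positive absolute constant, whose value may change between occurrences. For a finite measure $\mu$ we write $\mu(f)$ for the integral of $f$. The norm $\|\cdot\|$ of a signed measure on a finite set is its $\ell^1$ norm.

We work on the square grid with vertex set $\bbZ^2$ or $\bbT_L=(\bbZ/L\bbZ)^2$, always with $L\ge4$. A \emph{configuration} $\sigma$ assigns a spin $\pm1$ to each \emph{cell} (unit face) of the grid. A \emph{domain} is a maximal set of cells of equal spin connected through common sides. A \emph{wall edge} is an edge separating two cells of opposite spins. Let $d_x(\sigma)$ be the number of wall edges among the four sides of the cell $x$, and let $\sigma^x$ be $\sigma$ with the spin of $x$ reversed.

The \emph{zero-temperature Ising dynamics} is the Markov process $(\sigma_t)_{t\ge0}$ in which the cell $x$ flips at rate
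\[
\begin{cases}
0&\text{if }d_x\le1,\\
1/2&\text{if }d_x=2,\\
1&\text{if }d_x\ge3.
\end{cases}
\]
Equivalently, at the rings of its own rate $1$ Poisson clock, each cell adopts the majority spin of its four neighbours, tossing a fair coin in case of a tie. We refer to \cite{Liggett} for the construction and for the finite speed of propagation of information. The two constant configurations are the \emph{ground states}. The \emph{symmetric quench} is the process started from independent uniform spins.

\subsubsection{Walls}
\paragraph{Following a wall}
Orient each wall edge so that its plus cell is on its left. Every vertex meets $0$, $2$ or $4$ wall edges, half of them incoming. In the last case the four surrounding cells form a checkerboard and we call the vertex a \emph{contact}. The \emph{successor} of a wall edge is the wall edge leaving its head, where at a contact we choose to turn left. This defines a permutation of the wall edges, whose orbits are the \emph{walls}. Because of the left turns, all plus cells along a wall belong to the same domain.

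\paragraph{Straightness}
Given a wall edge $b$, let $a_1,a_2,\dots\in\Sigma=\{\pm(1,0),\pm(0,1)\}$ be the directions of $b$, its successor, and so on. We call this sequence the \emph{word} of $b$. Note that $a_{i+1}\neq-a_i$. Set $\gamma_k=a_1+\dots+a_k$, viewed in $\bbZ^2$ even on the torus. For an integer $n\ge1$ and $\delta\in(0,1)$, the word and the edge $b$ are called \emph{$(n,\delta)$-straight} if there exists $u\in\bbR^2$ with $|u|_1=1$ such that
\begin{equation}
\label{eq:straight}
\max_{0\le k\le n}|\gamma_k-ku|_1\le\delta n.
\end{equation}
As $|u|_1=1$, this limits backtracking as well as bending.

\paragraph{The typical edge}
Consider the process on $\bbZ^2$ with a translation invariant initial law. Fix a horizontal edge $b_1$ and a vertical edge $b_2$. The \emph{wall density} is
\[\rho(t)=\sum_{i=1}^2\bbP(b_i\text{ is a wall edge of }\sigma_t).\]
When $\rho(t)>0$, the probability that the \emph{typical wall edge} at time $t$ has a property $E$ is
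\[\hP_t(E)=\frac1{\rho(t)}\sum_{i=1}^2\bbP(b_i\text{ is a wall edge of $\sigma_t$ with property }E).\]

\subsection{Coarsening in the plane}
\label{subsec:plane}
Nanda, Newman and Stein \cite{NNS} proved that in the symmetric quench every cell flips infinitely often. The closest result to ours is the following description of late times, due to Camia, De Santis and Newman \cite[Theorems 2 and 3]{CDN}.
\begin{thm}
\label{th:CDN}
Consider the symmetric quench on $\bbZ^2$ and fix a finite box. With probability tending to $1$ as $t\to\infty$, the configuration $\sigma_t$ agrees in this box with a ground state or with a union of horizontal or of vertical stripes. Moreover, the lower limit of the probability that it agrees there with a given ground state is at least $1/4$.
\end{thm}
This theorem gives no rate, and we know of no published bound with the exponent $1/2$ for the symmetric quench. Our main result provides one.
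\begin{thm}
\label{th:main}
For the symmetric quench on $\bbZ^2$ and all $T\ge2$, $n\ge1$ and $\delta\in(0,1)$,
\[\frac1T\int_0^T\hP_t\big(\text{not $(n,\delta)$-straight}\big)\,dt\le\frac C{\delta^3}\left(\frac1n+\frac{n\log T}{\sqrt T}\right).\]
\end{thm}
Thus, at a typical time of order $T$, the radius of curvature of a typical wall is at least of order $\sqrt T/\log T$. The term $1/n$ accounts for the microscopic roughness of the wall. A bound on the size of domains follows at once.
\begin{cor}
\label{cor:domains}
Let $R$ be the smaller of the $\ell^1$ diameters of the two domains adjacent to a wall edge. For the symmetric quench on $\bbZ^2$ and any $r=r(T)=o(\sqrt T/\log T)$,
\[\lim_{T\to\infty}\frac1T\int_0^T\hP_t(R\ge r)\,dt=1.\]
\end{cor}
To see this, assume as we may that $r$ is an integer tending to infinity. The plus domain adjacent to a $(2r,1/2)$-straight edge has diameter at least $r$, and the minus domain is handled by reversing all spins.

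We stress that this is the lower bound half of the Lifshitz--Allen--Cahn law, averaged over time and seen from a typical wall edge. We do not prove that the symmetric quench cannot coarsen faster. Nor do we prove the related prediction that $\rho(t)$ is of order $t^{-1/2}$ (see \cite{Bray,CDN} and Section~\ref{sec:further}).

\subsection{Arbitrary initial laws}
\label{subsec:general}
General time-averaged bounds on coarsening, following Kohn and Otto \cite{KO}, are upper bounds on its speed. If the length scale is measured by $1/\rho$, there can be no general lower bound, as stripes may be frozen forever. Stripes are straight, however, and straightness does obey a general bound.
\begin{thm}
\label{th:general}
For any translation invariant initial law on $\bbZ^2$, any $T\ge2$ with $\rho(T)>0$ and all $n\ge1$ and $\delta\in(0,1)$,
\[\frac1T\int_0^T\hP_t\big(\text{not $(n,\delta)$-straight}\big)\,dt\le\frac C{\delta^3}\left(\frac1n+\frac n{\sqrt T}\log\frac{4T}{\rho(T)}\right).\]
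\end{thm}
\begin{rem}
\label{rem:optimal}
The exponent in Theorem~\ref{th:general} is optimal. Start from a uniformly shifted $2m$-periodic array of plus squares of side $m$ in a sea of minuses. No cell outside the squares ever flips, so no edge is ever $(5m,1/2)$-straight. For $m$ large, each square survives for a time at least $m^2/C$ with probability at least $1/2$, by \cite[Theorem 2]{CMST}. Hence $\rho(T)\ge1/(CT)$ for some $T$ of order $m^2$.
\end{rem}

\subsection{Ordering on the torus}
\label{subsec:torus}
\paragraph{Deterministic initial conditions}
On the torus no assumption on the initial state is needed. Let $\phi_{n,\delta}(\sigma)$ be the proportion of the wall edges of $\sigma$ which are not $(n,\delta)$-straight, with $\phi_{n,\delta}=0$ for the ground states.
\begin{thm}
\label{th:torus}
For any initial configuration on $\bbT_L$ and all $T\ge2$, $n\ge1$ and $\delta\in(0,1)$,
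\[\frac1T\int_0^T\bbE[\phi_{n,\delta}(\sigma_t)]\,dt\le\frac C{\delta^3}\left(\frac1{\min(n,L)}+\frac{n\log(LT)}{\sqrt T}\right).\]
\end{thm}

\paragraph{Random initial conditions}
Simulations of Spirin, Krapivsky and Redner \cite{SKR1,SKR2} indicate that the symmetric quench on $\bbT_L$ ends in a ground state with probability roughly $2/3$, usually in time of order $L^2$, and freezes into stripes otherwise. Taking $n$ larger than $L$ in Theorem~\ref{th:torus}, we obtain the following.
\begin{thm}
\label{th:ground}
Start the dynamics on $\bbT_L$ from i.i.d.\ spins with any density of pluses. Then for all $T\ge2$
\[\bbP(\sigma_T\text{ is a ground state})\ge\frac12-C\left(\frac1L+\frac{L\log(LT)}{\sqrt T}\right)^{1/5}.\]
In particular, this probability is at least $1/2-o(1)$ if $L\to\infty$ and $T/(L\log L)^2\to\infty$.
\end{thm}
The constant $1/2$ arises from the positive correlation of a horizontal and a vertical event. We borrow this idea from the proof of Theorem~\ref{th:CDN} in \cite{CDN}.

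\subsection{Organisation}
Section~\ref{sec:straight} contains a static inequality and an entropy estimate, which together yield Theorems~\ref{th:main} and~\ref{th:general}. Section~\ref{sec:torus} applies the same two tools to prove Theorems~\ref{th:torus} and~\ref{th:ground}. Open problems are collected in Section~\ref{sec:further}.

\section{Straightness of walls}
\label{sec:straight}
In Sections~\ref{subsec:static} and~\ref{subsec:entropy} we work on $\bbT_L$. Fix $n\ge1$ and $\delta\in(0,1)$. For a configuration $\sigma$, let
\begin{itemize}
\item $H(\sigma)$ be the number of wall edges;
\item $B(\sigma)$ be the number of wall edges which are not $(n,\delta)$-straight;
\item $U(\sigma)$ be the number of cells $x$ with $d_x(\sigma)\ge3$;
\item $X(\sigma)$ be the number of contacts.
\end{itemize}
Flipping $x$ changes $H$ by $4-2d_x$. A \emph{tie} is a pair $(\sigma,x)$ with $d_x(\sigma)=2$. The map $(\sigma,x)\mapsto(\sigma^x,x)$ is an involution of the set of ties. For a finite measure $\mu$ on configurations, we quantify the failure of detailed balance at ties by
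\[V(\mu)=\sum_{\text{ties }(\sigma,x)}|\mu(\sigma)-\mu(\sigma^x)|,\qquad D(\mu)=\sum_{\text{ties }(\sigma,x)}\frac{(\mu(\sigma)-\mu(\sigma^x))^2}{\mu(\sigma)+\mu(\sigma^x)},\]
with $0/0=0$. Since $\sum_xd_x=2H$, at most $H(\sigma)$ cells form a tie with $\sigma$. The Cauchy--Schwarz inequality therefore gives
\begin{equation}
\label{eq:CS}
V(\mu)^2\le2\mu(H)D(\mu).
\end{equation}

\subsection{A static inequality}
\label{subsec:static}
The geometric content of the paper is the following statement, in which time plays no role.
\begin{prop}
\label{prop:static}
Every finite measure $\mu$ on configurations on $\bbT_L$ satisfies
\[\mu(B)\le\frac C{\delta^3}\left(\frac{\mu(H)}{\min(n,L)}+nV(\mu)+n\mu(U)\right).\]
\end{prop}
We begin with contacts. It is known that a non-monotone wall can be deformed by flips at ties until a flip decreasing $H$ becomes available \cite{GNS,CDN}. From a contact this may take many flips. The point of the next lemma is that the contact can be recovered from any intermediate state, so the number of flips does not enter the bound.
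\begin{lem}
\label{lem:contacts}
We have $\mu(X)\le2V(\mu)+2\mu(U)$.
\end{lem}
\begin{proof}
Consider a configuration $\sigma$ with a marked contact, and choose coordinates with the contact at the origin. Let $x_j=[j-1,j]\times[0,1]$ and let $y_j$ be the cell just below $x_j$. For some sign $s$ we have $\sigma(x_0)=\sigma(y_1)=s$ and $\sigma(x_1)=\sigma(y_0)=-s$. Let $k\ge1$ be maximal such that
\[\sigma(x_j)=-s\quad\text{and}\quad\sigma(y_j)=s\qquad\text{for all }1\le j\le k.\]
Then $k<L$, and $\sigma(x_{k+1})=s$ or $\sigma(y_{k+1})=-s$. Call the contact \emph{upper} if the first alternative holds.

Given an upper contact, let $\sigma^{(j)}$ be obtained from $\sigma$ by flipping $x_1,\dots,x_{j-1}$, for $1\le j\le k$. In $\sigma^{(j)}$ the cell $x_j$ disagrees with $x_{j-1}$ and $y_j$, and for $j=k$ it also disagrees with $x_{k+1}$. Hence there is a smallest $J\le k$ with $d_{x_J}(\sigma^{(J)})\ge3$, and $(\sigma^{(j)},x_j)$ is a tie for each $j<J$. By the triangle inequality,
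\begin{equation}
\label{eq:telescope}
\mu(\sigma)\le\sum_{j<J}\left|\mu\big(\sigma^{(j)}\big)-\mu\big(\sigma^{(j+1)}\big)\right|+\mu\big(\sigma^{(J)}\big).
\end{equation}

The pair $(\sigma^{(j)},x_j)$ determines $j$, the marked contact and $\sigma$. Indeed, the row below $x_j$ has not been modified, so $y_0$ is the first cell to the left of $y_j$ whose spin differs from that of $y_j$. Therefore, when we sum \eqref{eq:telescope} over all configurations with a marked upper contact, each pair consisting of a configuration and a cell is used at most once. The sum is thus at most $V(\mu)+\mu(U)$. The remaining contacts are treated in the same way, with the two rows exchanged and $s$ replaced by $-s$.
\end{proof}

We now pass from configurations to words. Every wall on the torus is a cycle of some length $N\ge4$, and the words of its edges are $N$-periodic. Define a measure $Q_N$ on $\Sigma^{\bbZ/N\bbZ}$ by
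\[Q_N(w)=\sum_\sigma\mu(\sigma)\,\#\{\text{edges with word $w$ on walls of $\sigma$ of length }N\}.\]
It is invariant under cyclic shifts, because the successor map is a permutation, and $\sum_N\|Q_N\|=\mu(H)$. Let $\tau$ be the map exchanging the letters in positions $1$ and $2$, and let $\tau Q_N$ be the image of $Q_N$ under $\tau$.
\begin{lem}
\label{lem:swap}
We have $\sum_N\|Q_N-\tau Q_N\|\le40(V(\mu)+\mu(U))$.
\end{lem}
\begin{proof}
Give weight $\mu(\sigma)$ to each pair $(\sigma,b)$, where $b$ is a wall edge of $\sigma$. Pairs with $a_1=a_2$ do not contribute to $Q_N-\tau Q_N$. For any other pair, $b$ and its successor are two adjacent sides of a unique cell $x$. Call the pair \emph{free} if $d_x(\sigma)=2$ and no corner of $x$ is a contact in $\sigma$ or in $\sigma^x$. Call it \emph{blocked} otherwise. A given $(\sigma,x)$ arises from at most four edges $b$, and from at most one if it is a tie.

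For a free pair, write $v_0\to v_1\to v_2$ for the path formed by $b$ and its successor, and $v_1'$ for the fourth corner of $x$. Flipping $x$ replaces this path by $v_0\to v_1'\to v_2$ and preserves all other wall edges and their orientations. None of the four corners is a contact before or after the flip, so the rest of the wall is traversed exactly as before. Thus $(\sigma,b)\mapsto(\sigma^x,v_0v_1')$ is an involution of the set of free pairs, which preserves the length of the wall and applies $\tau$ to the word. Free pairs therefore contribute at most $V(\mu)$ to $\sum_N\|Q_N-\tau Q_N\|$.

Blocked pairs contribute at most twice their total weight. Those with $d_x(\sigma)\ge3$ weigh at most $4\mu(U)$. Ties for which a corner of $x$ is a contact in $\sigma$ weigh at most $4\mu(X)$. Ties for which a corner of $x$ is a contact in $\sigma^x$ weigh at most $4\mu(X)+V(\mu)$, since $\mu(\sigma)\le\mu(\sigma^x)+|\mu(\sigma)-\mu(\sigma^x)|$. Altogether,
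\[\sum_N\|Q_N-\tau Q_N\|\le3V(\mu)+8\mu(U)+16\mu(X),\]
and Lemma~\ref{lem:contacts} finishes the proof.
\end{proof}

The last ingredient says that almost exchangeable words without immediate reversals are straight.
\begin{lem}
\label{lem:words}
Let $N\ge4$ and let $Q$ be a finite shift invariant measure on $\Sigma^{\bbZ/N\bbZ}$ with $Q(a_2=-a_1)=0$. Set $\eps=\|Q-\tau Q\|$. For all $1\le m\le N$ and $\delta\in(0,1)$,
\begin{align}
\label{eq:taut}Q\left((m-|\gamma_m|_1)^2\right)&\le4m^3\eps,\\
\label{eq:words}Q\big(\text{not $(m,\delta)$-straight}\big)&\le\frac C{\delta^3}\left(\frac{\|Q\|}m+m\eps\right).
\end{align}
\end{lem}
\begin{proof}
Let $g:\Sigma^2\to[-1,1]$. For $2\le r\le N-1$, exchanging positions $r$ and $r+1$ leaves $a_1$ unchanged and, by shift invariance, moves $Q$ by $\eps$ in norm. Hence $|Q(g(a_1,a_{r+1}))-Q(g(a_1,a_r))|\le\eps$. Summing over $r$ and shifting, we get
\begin{equation}
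\label{eq:pairs}
\left|Q(g(a_i,a_j))-Q(g(a_1,a_2))\right|\le m\eps\qquad\text{for all }1\le i<j\le m.
\end{equation}

Let $m_E,m_W,m_N,m_S$ count the east, west, north and south steps among $a_1,\dots,a_m$. Then $m-|\gamma_m|_1=2\min(m_E,m_W)+2\min(m_N,m_S)$, so
\[(m-|\gamma_m|_1)^2\le8(m_Em_W+m_Nm_S)=8\,\#\{i<j\le m:a_j=-a_i\}.\]
By \eqref{eq:pairs}, each event $\{a_j=-a_i\}$ has measure at most $m\eps$. This proves \eqref{eq:taut}.

For $0\le k\le m$ put $z_k=\gamma_k-\frac km\gamma_m$. We can write $z_k=\sum_{i=1}^mc_ia_i$ with deterministic $c_i\in[-1,1]$ summing to $0$. Consequently,
\begin{equation}
\label{eq:bridge}
Q\left(|z_k|_2^2\right)=\sum_{i,j=1}^mc_ic_j\big(Q(a_i\cdot a_j)-Q(a_1\cdot a_2)\big)\le m\|Q\|+m^3\eps,
\end{equation}
where we used $a_1\cdot a_2\in\{0,1\}$ for the diagonal terms and \eqref{eq:pairs} for the others.

Let $K$ be the set of multiples of $\lfloor\delta m/8\rfloor+1$ in $[0,m]$, so that $|K|\le9/\delta$. Suppose that
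\begin{equation}
\label{eq:good}
m-|\gamma_m|_1\le\delta m/4\qquad\text{and}\qquad\max_{k\in K}|z_k|_2\le\delta m/4.
\end{equation}
Every integer in $[0,m]$ is within distance $\delta m/8$ of $K$, and $|z_{k+1}-z_k|_1\le2$. Hence $|z_k|_1\le3\delta m/4$ for all $0\le k\le m$. With $u=\gamma_m/|\gamma_m|_1$ we obtain
\[|\gamma_k-ku|_1\le|z_k|_1+\frac km(m-|\gamma_m|_1)\le\delta m,\]
so the word is $(m,\delta)$-straight. Finally, by \eqref{eq:taut}, \eqref{eq:bridge} and Markov's inequality, the set where \eqref{eq:good} fails has measure at most the right-hand side of \eqref{eq:words}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:static}]
Set $\eps_N=\|Q_N-\tau Q_N\|$. We claim that for every $N$
\begin{equation}
\label{eq:claim}
Q_N\big(\text{not $(n,\delta)$-straight}\big)\le\frac C{\delta^3}\left(\frac{\|Q_N\|}{\min(n,L)}+n\eps_N\right).
\end{equation}
The proposition follows by summing over $N$ and applying Lemma~\ref{lem:swap}.

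If $N\ge n$, then \eqref{eq:claim} follows from \eqref{eq:words} with $m=n$.

If $L\le N<n$, we apply \eqref{eq:words} with $m=N$ and $\delta/2$ in place of $\delta$. This suffices, since an $N$-periodic word which is $(N,\delta/2)$-straight is $(n,\delta)$-straight. Indeed, for $k=qN+r\le n$ with $0\le r<N$ we have $\gamma_k=q\gamma_N+\gamma_r$, and so $|\gamma_k-ku|_1\le(q+1)\delta N/2\le\delta n$.

If $N<\min(n,L)$, then $\gamma_N\in L\bbZ^2$ and $|\gamma_N|_1<L$, so $\gamma_N=0$. Now \eqref{eq:taut} with $m=N$ gives $\|Q_N\|\le4N\eps_N\le4n\eps_N$, which implies \eqref{eq:claim}.
\end{proof}

\subsection{Entropy production}
\label{subsec:entropy}
To use Proposition~\ref{prop:static}, we need to bound $D$ and $U$ along the evolution. The bound on $U$ is the energy argument of \cite{NNS}. The bound on $D$ adapts Holley's free energy computation \cite{Holley}, with an auxiliary parameter $\lambda$ in place of the infinite inverse temperature.
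\begin{lem}
\label{lem:entropy}
Let $\mu_t$ be the law at time $t$ of the dynamics on $\bbT_L$ with an arbitrary initial law. For all $T,\lambda>0$,
\begin{align}
\label{eq:energy}\int_0^T\mu_t(U)\,dt&\le\mu_0(H)/2,\\
\label{eq:entropy}\int_0^TD(\mu_t)\,dt&\le3\lambda\mu_0(H)+2+2(T+2)L^2e^{-\lambda}.
\end{align}
\end{lem}
\begin{proof}
No allowed flip increases $H$, while a cell with $d_x\ge3$ flips at rate $1$ and decreases $H$ by at least $2$. Thus $\frac d{dt}\mu_t(H)\le-2\mu_t(U)$, which gives \eqref{eq:energy}.

Let $S(t)=-\sum_\sigma\mu_t(\sigma)\log\mu_t(\sigma)$. This function is continuous and nonnegative. For $t>0$ the support of $\mu_t$ does not depend on $t$ and is closed under allowed flips. Summing over $\sigma$ in this support, we have
\[S'(t)=\frac12\sum_{\text{ties }(\sigma,x)}\mu_t(\sigma)\log\frac{\mu_t(\sigma)}{\mu_t(\sigma^x)}+\sum_{(\sigma,x):\,d_x(\sigma)\ge3}\mu_t(\sigma)\log\frac{\mu_t(\sigma)}{\mu_t(\sigma^x)}.\]
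Symmetrising the first sum and using $(a-b)\log(a/b)\ge2(a-b)^2/(a+b)$ for $a,b>0$, we see that the first term is at least $D(\mu_t)/2$. For the second we use $a\log(a/b)\ge-\lambda a-e^{-\lambda}b$, which follows from $\log y\le\lambda+e^{-\lambda}y$. As $\sum_{\sigma,x}\mu_t(\sigma^x)\le L^2$, we obtain
\begin{equation}
\label{eq:derivative}
D(\mu_t)/2\le S'(t)+\lambda\mu_t(U)+L^2e^{-\lambda}.
\end{equation}

A configuration is determined by its wall edges up to a global sign, so $\sum_\sigma e^{-\lambda H(\sigma)}\le2(1+e^{-\lambda})^{2L^2}$. By Jensen's inequality,
\[S(T)\le\lambda\mu_T(H)+\log\sum_\sigma e^{-\lambda H(\sigma)}\le\lambda\mu_0(H)+1+2L^2e^{-\lambda}.\]
Integrating \eqref{eq:derivative} and inserting this bound and \eqref{eq:energy} yields \eqref{eq:entropy}.
\end{proof}

\subsection{Proof of Theorems \ref{th:main} and \ref{th:general}}
\begin{proof}[Proof of Theorem~\ref{th:general}]
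Restrict $\sigma_0$ to the cells of $[0,L]^2$ and use it as the initial condition on $\bbT_L$. Let $\mu_t^L$ be the resulting law at time $t$. Whether an edge is a wall edge, and whether it is $(n,\delta)$-straight, depends only on the cells within distance $n+2$ of it. By finite speed of propagation and translation invariance, for each fixed $t$,
\begin{equation}
\label{eq:limit}
\frac{\mu_t^L(H)}{L^2}\longrightarrow\rho(t),\qquad\frac{\mu_t^L(B)}{L^2}\longrightarrow\rho(t)\beta(t)\qquad(L\to\infty),
\end{equation}
where $\beta(t)=\hP_t(\text{not $(n,\delta)$-straight})$. In particular, the continuous function $\rho\le2$ is nonincreasing, and so positive on $[0,T]$.

Set $\lambda=\log(4T/\rho(T))>1$, so that $2(T+2)e^{-\lambda}\le\rho(T)$. Divide $[0,T]$ into at most $\log_2(4/\rho(T))\le2\lambda$ intervals, on each of which $\rho$ varies by a factor of at most $2$. Let $I$ be one of them and let $s$ be its left endpoint. Write $h=\mu_s^L(H)$. We integrate Proposition~\ref{prop:static} over $I$, using \eqref{eq:CS}, the Cauchy--Schwarz inequality in time, and \eqref{eq:energy} for the process started at time $s$. This gives
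\[\int_I\mu_t^L(B)\,dt\le\frac C{\delta^3}\left(\frac{h|I|}{\min(n,L)}+n\left(h|I|\int_ID(\mu_t^L)\,dt\right)^{1/2}+nh\right).\]
By \eqref{eq:entropy}, the inner integral is at most $3\lambda h+2+L^2\rho(T)$. Divide by $L^2$ and let $L\to\infty$. From \eqref{eq:limit}, bounded convergence and $\rho(T)\le\rho(s)$ we get
\[\int_I\rho(t)\beta(t)\,dt\le\frac{C\rho(s)}{\delta^3}\left(\frac{|I|}n+n\sqrt{\lambda|I|}+n\right).\]
Since $\rho\ge\rho(s)/2$ on $I$, the unknown density cancels. Summing over the intervals and using $\sum_I\sqrt{|I|}\le\sqrt{2\lambda T}$, we conclude that
\[\int_0^T\beta(t)\,dt\le\frac C{\delta^3}\left(\frac Tn+n\lambda\sqrt T\right).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Theorem~\ref{th:general}, it is enough to check that $\rho(T)\ge1/(CT)$ for $T\ge2$. Take two cells in the same row at distance $m=\lceil C_0T\rceil$, where $C_0$ is a large absolute constant. For each of them, consider its spin at time $T$ when all clocks at distance more than $m/3$ from it are switched off. These two spins are independent and uniform. By finite speed of propagation, each equals the true spin with probability at least $9/10$. The true spins thus differ with probability at least $1/4$. When they do, one of the $m$ vertical edges between the two cells is a wall edge, so $m\rho(T)\ge1/4$.
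\end{proof}

\section{The torus}
\label{sec:torus}
\subsection{Proof of Theorem \ref{th:torus}}
The value of $H(\sigma_t)$ need not be concentrated, so we now group configurations according to $H$ itself rather than times according to its mean. Set $\lambda=\log((T+2)L^2)\le C\log(LT)$ and
\[\Omega_k=\{\sigma:2^{k-1}<H(\sigma)\le2^k\},\qquad k\ge1.\]
These sets cover all configurations other than the ground states. As $H\le2L^2$, at most $2\lambda$ of them are nonempty. Let $T_k$ be the expected time spent in $\Omega_k$ during $[0,T]$, so that $\sum_kT_k\le T$.

Fix $k$ and let $\zeta$ be the hitting time of $\Omega_k$. On the event $\zeta<T$, condition on the process up to time $\zeta$. Let $\mu_s$ be the conditional law of $\sigma_{\zeta+s}$, and let $\nu_s$ be its restriction to $\Omega_k$, without normalisation. Flips at ties preserve $H$, so $D(\nu_s)\le D(\mu_s)$. By the strong Markov property and Lemma~\ref{lem:entropy},
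\[\int_0^{T-\zeta}\nu_s(U)\,ds\le2^k,\qquad\int_0^{T-\zeta}D(\nu_s)\,ds\le C\lambda2^k.\]
Moreover, $\nu_s(H)\le2^k\|\nu_s\|$ and $\nu_s(\phi_{n,\delta})\le2^{1-k}\nu_s(B)$. Write $\Theta=\int_0^{T-\zeta}\|\nu_s\|\,ds$. Applying Proposition~\ref{prop:static} and \eqref{eq:CS} to $\nu_s$, followed by the Cauchy--Schwarz inequality in time, we find
\[\int_0^{T-\zeta}\nu_s(\phi_{n,\delta})\,ds\le\frac C{\delta^3}\left(\frac\Theta{\min(n,L)}+n\sqrt{\lambda\Theta}+n\right).\]
Since $\bbE[\Theta;\zeta<T]=T_k$, Jensen's inequality gives
\[\int_0^T\bbE[\phi_{n,\delta}(\sigma_t);\sigma_t\in\Omega_k]\,dt\le\frac C{\delta^3}\left(\frac{T_k}{\min(n,L)}+n\sqrt{\lambda T_k}+n\right).\]
The theorem follows by summing over the nonempty $\Omega_k$, as $\sum_k\sqrt{T_k}\le\sqrt{2\lambda T}$.\qed

\subsection{Proof of Theorem \ref{th:ground}}
We will use Harris's theorem \cite{Harris} (see also \cite[Theorem II.2.14]{Liggett}): for an attractive spin system started from a product measure, any two increasing events of the configuration at time $t$ are positively correlated. Our dynamics is attractive, because the flip rate is nondecreasing in $d_x$. This limits the probability of seeing even one long straight wall.
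\begin{lem}
\label{lem:FKG}
Start the dynamics on $\bbT_L$ from i.i.d.\ spins. Let $0<\delta\le1/100$ and $n\ge L/\delta$. Then for every $t\ge0$
\[\bbP\big(\sigma_t\text{ has an $(n,\delta)$-straight wall edge}\big)\le\frac12+C\delta.\]
\end{lem}
\begin{proof}
Extend $\sigma_t$ periodically to the plane, and let $O\subset\bbR^2$ be the interior of the union of the closed plus cells. For $\theta\in[0,2\pi)$, use the orthonormal coordinates obtained by rotating the standard ones by $\theta$, and let $\Lambda_\theta$ be the square $[-n/8,n/8]^2$ in these coordinates. Let $A_\theta$ be the event that a continuous path in $O\cap\Lambda_\theta$ joins the left and right sides of $\Lambda_\theta$. Define $A_\theta'$ likewise with the top and bottom sides. Both events are increasing. They have the same probability $q$, since the law of $\sigma_t$ is invariant under rotation by $\pi/2$. By Harris's theorem,
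\begin{equation}
\label{eq:FKG}
\bbP(\text{exactly one of $A_\theta,A_\theta'$ occurs})\le2q-2q^2\le1/2.
\end{equation}

Now fix a configuration with an $(n,\delta)$-straight edge, and let $u$ be as in \eqref{eq:straight}. Lift the first $n$ steps of its wall to a curve in the plane, parametrised by $[-n/2,n/2]$. Translate it by an element of $L\bbZ^2$ so that the midpoint of the approximating segment is within distance $L$ of the origin. This curve is disjoint from $O$. Pushing it slightly to its left gives a second curve, within distance $1$ of the first, which is contained in $O$. Indeed, at a left turn the second curve stays inside one plus cell, and at a straight passage it moves between two adjacent plus cells. A right turn never occurs at a contact, so there it goes round the vertex through three plus cells. As $\delta n\ge L\ge1$, each of the two curves $\Gamma$ satisfies
\begin{equation}
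\label{eq:tube}
|\Gamma(s)-su|_2\le3\delta n\qquad\text{for all }|s|\le n/2.
\end{equation}

Write $u=(u_1,u_2)$ and $\Gamma=(\Gamma_1,\Gamma_2)$ in the rotated coordinates, and suppose that $|u_2|\le(1-50\delta)|u_1|$. The Euclidean norm of $u$ is at least $1/\sqrt2$, so $|u_1|\ge1/2$. By \eqref{eq:tube}, the values $\Gamma_1(\pm n/2)$ have opposite signs and modulus at least $n/4-3\delta n>n/8$. Furthermore, whenever $|\Gamma_1(s)|\le n/8$, we have
\[|\Gamma_2(s)|\le(1-50\delta)(n/8+3\delta n)+3\delta n<n/8.\]
Hence both curves contain a left-right crossing of $\Lambda_\theta$. The one inside $O$ realises $A_\theta$. The one disjoint from $O$ meets every top-bottom crossing, and so rules out $A_\theta'$. Symmetrically, if $|u_1|\le(1-50\delta)|u_2|$, then $A_\theta'$ occurs and $A_\theta$ does not.

The angles $\theta$ for which neither condition on $u$ holds form a proportion at most $C\delta$ of $[0,2\pi)$. Averaging \eqref{eq:FKG} over $\theta$ proves the lemma.
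\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ground}]
Set $\eta=1/L+L\log(LT)/\sqrt T$, $\delta=\eta^{1/5}$ and $n=\lceil L/\delta\rceil$. We may assume that $\delta\le1/100$, since otherwise the claim is trivial for $C$ large. If $\sigma_t$ is not a ground state, then either it has an $(n,\delta)$-straight wall edge or $\phi_{n,\delta}(\sigma_t)=1$. Ground states are absorbing, so Lemma~\ref{lem:FKG} gives, for every $t\le T$,
\[\bbP(\sigma_T\text{ is not a ground state})\le\frac12+C\delta+\bbE[\phi_{n,\delta}(\sigma_t)].\]
By Theorem~\ref{th:torus}, integrated over the initial condition, the average of the last term over $t\in[0,T]$ is at most $C\delta^{-4}\eta=C\delta$.
\end{proof}

\section{Further directions}
\label{sec:further}
Theorem~\ref{th:main} controls the shape of walls, but not the distance between them. Long parallel walls at a spacing much smaller than $\sqrt t$ are compatible with all our estimates. Ruling them out requires more input from the initial law, since Theorem~\ref{th:general} also covers frozen stripes.
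\begin{ques}
For the symmetric quench on $\bbZ^2$, is $\rho(t)\le t^{-1/2+o(1)}$?
\end{ques}

In the opposite direction, one expects the exponents in Theorems~\ref{th:main} and~\ref{th:ground} to be exact for the symmetric quench. Remark~\ref{rem:optimal} shows optimality only over general initial laws. The difficulty is that a thin strip, once cut, retracts much faster than diffusively, and we cannot exclude that such events spread order over long distances.

Lastly, entropy production is equally available at positive temperature and in higher dimensions, whereas Proposition~\ref{prop:static} relies on walls being lattice paths whose steps are exchanged by single flips. At low positive temperature in the plane, one could try to exchange whole irreducible pieces of an interface instead.

\end{document}
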